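\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\d{{\partial}}
\def\e{\varepsilon}
\def\cL{{\mathcal L}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up in the conservative case]{Blow-up for Conservative Semilinear Wave Equations and Supercritical Focusing of Spherical Pulses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation $\square u+i|\d_tu|^{p-1}\d_tu=0$ conserves the free energy. We prove that it has solutions which blow up in finite time from smooth, compactly supported data, for every $p>1$ and in every dimension $d\geq2$. This includes the powers for which the energy is subcritical. We then address the question of Carles and Rauch on spherical pulses of supercritical amplitude in $\R^{1+3}$. When $p$ is an odd integer, every such pulse with an incoming part can be made to blow up before it reaches the focus, by a perturbation of its data smaller than any power of the wavelength.
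\end{abstract}
\maketitle

\section{Introduction}

Consider complex valued solutions of
\begin{equation}\label{eq:nlw}
\square u+a|\d_tu|^{p-1}\d_tu=0,\qquad (t,x)\in[0,T]\times\R^d,
\end{equation}
where $\square=\d_t^2-\Delta_x$ and $1<p<\infty$. The energy $\int|\d_tu|^2+|\nabla u|^2$ decreases if $a>0$, increases if $a<0$, and is constant if $a$ is pure imaginary. This paper is about the last, conservative, case.

In \cite{CR1,CR2,CR3}, Carles and Rauch took $d=3$ and the spherical pulses
\begin{equation}\label{eq:data}
u\big|_{t=0}=\e^{J+1}U_0\Big(r,\frac{r-r_0}\e\Big),\qquad
\d_tu\big|_{t=0}=\e^{J}U_1\Big(r,\frac{r-r_0}\e\Big).
\end{equation}
Here $r=|x|$, $r_0>0$, and the $U_j(r,z)$ are real, smooth, and supported in $|z|\le z_0$. As $\e\to0$, the incoming part of the pulse focuses at $(t,x)=(r_0,0)$. Let $p>2$ and $\alpha=(p-1)J\geq0$. In agreement with the formal analysis of \cite{HK}, the nonlinearity is negligible if $\alpha>p-2$, and acts through a scattering operator if $\alpha=p-2$. In the supercritical case $\alpha<p-2$, it is shown in \cite{CR3} that the pulses are absorbed when $a>0$, as are the wave trains of \cite{JMR1,JMR2}, and that they form an unbounded family when $a<0$.

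The conservative supercritical case was left as a question in \cite{CR3}. The closest result we know is that of Carles and Lannes \cite{CL}, who found a phase shift of order $\log\e$ in a simplified model of the borderline case $\alpha=0=p-2$. To our knowledge, it was not even known whether the conservative equation can develop a singularity. We prove that it can for all powers, and that supercritical pulses are $O(\e^\infty)$ close to doing so.

\begin{defin}
Smooth Cauchy data \emph{blow up at} $(T_*,x_*)$ if \eqref{eq:nlw} has a $C^\infty$ solution with these data in the cone $\{0\le t<T_*,\ |x-x_*|\le T_*-t\}$, and $\d_tu$ is unbounded in this cone.
\end{defin}

By the energy inequality, solutions with $\d_tu$ bounded are unique in truncated cones. So such data have no solution with $\d_tu\in L^\infty_{\rm loc}([0,T_*]\times\R^d)$.

\begin{theo}[Blow-up for every power]\label{th:all}
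Let $d\geq2$, $p>1$ and $a\in i\R\setminus\{0\}$. There exist data in $C_c^\infty(\R^d;\C)^2$ which blow up at some point $(T_*,x_*)$.
\end{theo}

\begin{theo}[Supercritical pulses]\label{th:pulse}
Let $d=3$, $a\in i\R\setminus\{0\}$, let $p\geq3$ be an odd integer, and $0\le\alpha<p-2$. Assume that the incoming profile $(U_1+\d_zU_0)(r_0,\cdot)$ is not identically zero. For small $\e$ there are real functions $\varphi_0^\e,\varphi^\e_1\in C_c^\infty(\R^3)$, supported in $\{|r-r_0|\le C\e\}$, with
$$\|\varphi_j^\e\|_{C^k}=O(\e^k)\quad\text{for every }k,$$
such that the sum of \eqref{eq:data} and $(\varphi_0^\e,\varphi_1^\e)$ blows up at a point $(T^\e_*,x^\e_*)$. This happens before the pulse reaches the focus:
$$r_0-T_*^\e\sim r_0\,\e^{\frac{\alpha}{p-2}}\,|\log\e|^{-\frac{300}{p-2}}\gg\e .$$
\end{theo}

\begin{rema}
The energy is invariant under the scaling of \eqref{eq:nlw} when $p=1+2/d$, and it is subcritical for smaller $p$. Theorem~\ref{th:all} does not see this threshold. In this it differs from the blow-up results \cite{SWZ,CIP} for the defocusing equation $\square u+|u|^{p-1}u=0$, which concern supercritical powers.

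The assumption $d\geq2$ cannot be dropped. If $d=1$, the functions $v_\pm=(\d_t\mp\d_x)u$ satisfy
$$(\d_t\pm\d_x)|v_\pm|\le C(|v_+|+|v_-|)^{p-1}|v_\mp|,$$
and the energy bounds the integral of $|v_\mp|^2$ along the characteristics of $\d_t\pm\d_x$. For $p\le2$, Gronwall's lemma then excludes blow-up.
\end{rema}

\begin{rema}
Nothing like Theorem~\ref{th:pulse} happens for subcritical pulses. For $\alpha>p-2$, the estimates of \cite{CR3} and finite speed of propagation bound $\int_0^{r_0+C\e}\|\d_tu\|_{L^\infty}^{p-1}dt$ uniformly in $\e$. Perturbations of size $O(\e^\infty)$ therefore keep this size while the pulse crosses the focus.

Our perturbations are not radial, and we do not decide whether the unperturbed pulse blows up. We assume that $p$ is odd in Theorem~\ref{th:pulse} so that the equation is smooth where the pulse vanishes. The exponent $300$ has no significance.
\end{rema}

Let us describe the mechanism. A very thin pulse, superposed on a given solution, obeys an ordinary differential equation along a light ray (see \cite{AR} for the geometric optics of pulses). The coefficient of this equation is the trace $w(t)$ of $\d_tu$ on the ray. If the phase of $w$ is suitably modulated, an exponentially small pulse grows to the size of $w$, and then, by resonance, to any prescribed multiple of that size.

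The main observation is that one pulse can provide this modulation for another. A ray tilted by an angle $\sqrt{2\ell}$ needs unit time to cross a pulse of thickness $\ell$, so it reads the profile of that pulse as a function of time. The profile is at our disposal. We shape it so that it amplifies a second, much thinner pulse, which travels along the tilted ray, and we repeat. The amplitudes tend to infinity in finite time, while the initial values of the pulses are summable in $C^\infty$.

The strategy of an infinite cascade, in which each layer amplifies the next, is due to C\'ordoba, Mart\'\i nez-Zoroa and Zheng \cite{CMZ,CMZZ}. It has recently led to blow-up from smooth data for the unforced Euler equations; see \cite{Z,ABC}, and \cite{La} for further contributions, including that of OpenAI. As in \cite{Z}, we correct each layer to an exact solution in a Gevrey class. Overcoming an exponential instability with a very accurate approximate solution is an idea of Grenier \cite{G}. The amplification mechanism used here appears to be new, and the proofs use no result from these papers.

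Section~\ref{sec:ray} contains stability results for the equation along a ray. In Section~\ref{sec:exist}, we turn its solutions into exact solutions of \eqref{eq:nlw}. The cascade is built in Section~\ref{sec:cascade}. We start it from a plane wave in Section~\ref{sec:plane}, which proves Theorem~\ref{th:all}, and from a spherical pulse in Section~\ref{sec:super}, which proves Theorem~\ref{th:pulse}.

\section{Stability along a ray}\label{sec:ray}

Multiplying $u$ by a positive constant, and conjugating if necessary, we assume that $a=i$. Set
$$f(z)=|z|^{p-1}z,\qquad \cL(z)=-\tfrac i2Df(z),\qquad \nu(\rho)=\tfrac12(\rho^{p-1}-1).$$
We identify $\C$ with $\R^2$. Since $Df(z)$ is symmetric, $\cL(z)$ is traceless.

Throughout, $\Lambda$ and $N$ are large parameters and $T\le1$. In expressions such as $\Lambda^C$, the exponent depends only on $p$ and $d$. We write $x\asymp y$ if $x=O(y)$ and $y=O(x)$. A number $z$ is \emph{$\Lambda$-admissible} if $|z|\le\Lambda$ and, unless $p$ is an odd integer, $|z|\geq1/\Lambda$.

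Given $w\in C([0,T];\C)$, the equation along the ray is
\begin{equation}\label{eq:ray}
\dot V=-\tfrac i2\big(f(w+V)-f(w)\big).
\end{equation}
It says that $E_{w+V}-E_w$ is constant, where
$$E_w(t):=w(t)+\frac i2\int_0^tf(w(t'))\,dt'.$$

\begin{defin}
The \emph{family of size $\sigma\in\R\setminus\{0\}$ over $w$} consists of the solutions $V(t,s)$ of \eqref{eq:ray} with $V(0,s)=\sigma s$, $0\le s\le1$. It is \emph{$\Lambda$-tame} if all values of $w+V$ are $\Lambda$-admissible and
$$|\d_sV(t',s')|\le\Lambda|\d_sV(t,s)|\le\Lambda^2\qquad\text{for all }t'\le t\text{ and all }s,s'.$$
Its \emph{weight} is $W(t)=\max_{t'\le t,\ s}|\d_sV(t',s)|$.
\end{defin}

Thus $W$ is nondecreasing, $W(0)=|\sigma|$, and $|V|\le W\le\Lambda$ for a tame family. The function $\d_sV$ solves $\dot\phi=\cL(w+V)\phi$. The next lemma shows that one such solution controls all the others.

\begin{lem}\label{lem:lin}
Let $B(t)$ be traceless, and let $\phi\neq0$ solve $\dot\phi=B\phi$, with $|\phi(t')|\le\Gamma|\phi(t)|$ for $t'\le t$. Set $G=2\Gamma^2(1+\int\|B\|)$. Then the propagator from time $t'$ to time $t\geq t'$ has norm at most $G|\phi(t)|/|\phi(t')|$.

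If $\eta:=G\int\|\tilde B-B\|\le1$, the solution of $\dot{\tilde\phi}=\tilde B\tilde\phi$, $\tilde\phi(0)=\phi(0)$, satisfies $|\tilde\phi-\phi|\le2\eta|\phi|$.
\end{lem}

\begin{proof}
Write any solution as $x\phi+iy\phi/|\phi|^2$, with $x,y$ real. Then $y$ is a Wronskian, hence constant, and $|\dot x|\le2\|B\||y|/|\phi|^2$. If the solution has modulus one at time $t'$, then $|x(t')|\le1/|\phi(t')|$ and $|y|\le|\phi(t')|$. This gives the first assertion. The second follows from Duhamel's formula and Gronwall's lemma for $|\tilde\phi-\phi|/|\phi|$.
\end{proof}

In particular, along any member of a $\Lambda$-tame family, the propagator of the linearized equation is bounded by $\Lambda^CW(t)/W(t')$.

The families we use pass through three regimes, described by the next three lemmas. At first they are linear.

\begin{lem}\label{lem:small}
There is $m_0=m_0(p)$ with the following property. Let $w$ and $w'$ have $2\Lambda$-admissible values on $[0,t_0]$. Let $\dot\phi=\cL(w)\phi$, $\phi(0)=1$, with $|\phi(t')|\le\Lambda|\phi(t)|$ for $t'\le t\le t_0$. If
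$$\int_0^{t_0}\|\cL(w')-\cL(w)\|\,dt+|\sigma\phi(t_0)|\le\Lambda^{-m_0},$$
then the family of size $\sigma$ over $w'$ satisfies $|\d_sV-\sigma\phi|\le\Lambda^{-1}|\sigma\phi|$ on $[0,t_0]$.
\end{lem}

\begin{proof}
As long as $|\d_sV|\le2|\sigma\phi|$ for all $s$, we have $|V|\le2\Lambda^{1-m_0}$, so that $\int\|\cL(w'+V)-\cL(w)\|\le\Lambda^{C-m_0}$. Conclude by Lemma~\ref{lem:lin} and continuity.
\end{proof}

Next, they leave a saddle. Let $F(\tau,X)$, $\tau\le\tau_*$, be a planar vector field, continuous in $\tau$ and smooth in $X$, with $F(\tau,0)=0$. Assume that it has period $\Pi$ for $\tau\le0$, and that its linearization at $X=0$ has real Floquet solutions
$$\phi_\pm(\tau-\Pi)=e^{\mp\lambda\Pi}\phi_\pm(\tau),\qquad\tau\le0,\quad\lambda>0 .$$
If $\phi_+$ is normalized to be small, the unstable manifold theorem provides solutions $X_*(\tau,s)$, $0\le s\le1$, with
\begin{equation}\label{eq:unst}
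X_*(\tau,0)=0,\qquad\d_sX_*=\phi_++O(|\phi_+|^2)\quad\text{for }\tau\le0.
\end{equation}
We take $\phi_+$ so small that the first coordinate of $\d_sX_*$ in the basis $(\phi_+,\phi_-)$ exceeds $1/2$. We assume that these solutions exist up to $\tau_*\geq0$, and call them the \emph{unstable family}. The following is a form of the inclination lemma.

\begin{lem}\label{lem:saddle}
Let $\tau_1\to\infty$ in $\Pi\mathbb N$. Suppose that $\tilde F(\tau,0)=0$, and that $\tilde F-F=o(1/\tau_1)$ in $C^1_X$, within a fixed distance of the unstable family and uniformly on $[-\tau_1,\tau_*]$. Let $X(\tau,s)$ solve $\dot X=\tilde F(\tau,X)$, with
$$X(-\tau_1,0)=0,\qquad\d_sX(-\tau_1,s)=e^{-\lambda\tau_1}\big(\phi_+(0)+\beta\phi_-(0)+o(1)\big),$$
where $\beta=O(1)$ does not depend on $s$. Then $X=X_*+o(1)$ and $|\d_sX|\asymp e^{\lambda\tau}$ uniformly on $[-\tau_1,\tau_*]\times[0,1]$. Moreover $X(\tau_*,\cdot)\to X_*(\tau_*,\cdot)$ in $C^1$.
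\end{lem}

\begin{proof}
On $[-\tau_1,0]$, put $\xi=\beta e^{-2\lambda\tau_1}\phi_-=O(e^{-\lambda\tau_1})$ and
$$Y=\d_sX-\d_sX_*-\xi,\qquad y=e^{-\lambda\tau}\max_s|Y|.$$
Then $y(-\tau_1)=o(1)$ and $|X-X_*|\le e^{\lambda\tau}y+|\xi|$. As long as $y$ is small, subtracting the variational equations gives
$$|\dot Y-D_XF(\tau,0)Y|\le e^{\lambda\tau}\big(o(1/\tau_1)+O(e^{\lambda\tau})y\big).$$
The propagator of $D_XF(\tau,0)$ is $O(e^{\lambda(\tau-\tau')})$, so Gronwall's lemma yields $y=o(1)$. On $[0,\tau_*]$, use continuous dependence and the fact that $\d_sX_*\neq0$.
\end{proof}

Finally, they rotate almost freely.

\begin{lem}\label{lem:free}
Let $\mathcal E$ be continuous on $[0,\bar\tau]$, $\bar\tau\le N^4$, with $\mathcal E(0)=0$ and $|\mathcal E|\le2N^{-20}$. If $|Z_0|\asymp1$, the solution of $Z(\tau)=Z_0-\frac i2\int_0^\tau f(Z)+\mathcal E(\tau)$ exists on $[0,\bar\tau]$, and
$$Z(\tau)=Z_0\,e^{-i|Z_0|^{p-1}\tau/2}+O(N^{-12}).$$
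The propagators of $\dot\phi=\cL(Z)\phi$, forward and backward, are $O(N^4)$.
\end{lem}

\begin{proof}
Let $Z^0$ be the explicit term. Differentiating it in $Z_0$ shows that the propagators of $\cL(Z^0)$ are $O(N^4)$. The function $y=Z-Z^0-\mathcal E$ solves $\dot y=\cL(Z^0)y+O(N^{-20}+|y|^2)$. Hence $\sup|y|=O(N^8)(N^{-20}+\sup|y|^2)$, and $y=O(N^{-12})$ by continuity. Then $N^4\int\|\cL(Z)-\cL(Z^0)\|=O(N^{-4})$, which gives the last assertion.
\end{proof}

\section{Existence of thin pulses}\label{sec:exist}

For $R=(R_1,\dots,R_d)$, introduce the pointwise Gevrey norm in the space variables,
$$|g|_R(x)=\sup_{\gamma\in\mathbb N^d}\frac{R^\gamma}{\gamma!^2}\,|\d_x^\gamma g(x)|.$$
A scalar $R$ stands for $(R,\dots,R)$. Leibniz' formula and the bound $\sum_k\binom nk^{-1}\le3$ give $|gh|_R\le3^d|g|_R|h|_R$. So the jets at $x$ of finite norm form a Banach algebra. For $0<\theta<1$, at the point $x$,
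\begin{equation}\label{eq:gev}
|\d_jg|_{(1-\theta)R}\le\frac{C}{\theta^2R_j}|g|_R,\qquad|g-g(x)|_{\theta R}\le\theta|g|_R .
\end{equation}
Expanding $f$ in a power series about a $\Lambda$-admissible number $z$, we find
\begin{equation}\label{eq:comp}
|f(z+g)-f(z+h)-Df(z)(g-h)|_R\le\Lambda^C\big(|g|_R+|h|_R\big)|g-h|_R
\end{equation}
whenever $|g|_R,|h|_R\le\Lambda^{-2}$. The same holds for $Df$ in place of $f$.

\begin{defin}
Let $D$ be the intersection of $[0,T]\times\R^d$ with any collection of half-spaces $\{t-\omega\cdot x\le c_\omega\}$, $|\omega|=1$, and let $D(t)$ be its section at time $t$. Let $u$ be a smooth solution in $D$, and let $e$ be a unit vector. The triple $(u,D,e)$ is \emph{$\Lambda$-regular} if
\begin{itemize}
\item $B(te,1/\Lambda)\subset D(t)\subset B(0,\Lambda)$ for $0\le t\le T$;
\item in $D$, the values of $\d_tu$ are $\Lambda$-admissible, and $|\d_tu|_{1/\Lambda}\le\Lambda$.
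\end{itemize}
Its \emph{trace} is $w(t)=\d_tu(t,te)$.
\end{defin}

Such a set $D$ contains the backward cone of each of its points. The next proposition says that any path $s=S(t)$ through a tame family is, up to a small error, the trace of a new exact solution.

\begin{prop}\label{prop:add}
There is $K=K(p,d)>1$ such that the following holds for large $\Lambda$. Let $(u,D,e)$ be $\Lambda$-regular with trace $w$. Let $V$ be a $\Lambda$-tame family over $w$, of size $\sigma$ and weight $W$. Let $S:[0,T]\to[0,1]$ be $\Lambda$-Lipschitz, with $S(0)=0$. Then there is a $\Lambda^K$-regular triple $(u',D',e')$ on $[0,T]$, with $D'\subset D$ and $|e'-e|\le\Lambda^{-4}$, such that:
\begin{enumerate}
\item[(i)] its trace satisfies $|w'(t)-w(t)-V(t,S(t))|\le1/\Lambda$;
\item[(ii)] $|\d_t(u'-u)|_{\Lambda^{-K}}\le\Lambda^KW(t)+\exp(-\Lambda)$ in $D'$;
\item[(iii)] the Cauchy data of $u'-u$ are restrictions of real functions $\varphi_0,\varphi_1\in C_c^\infty(B(0,1/\Lambda))$, with $|\varphi_j|_{\Lambda^{-K}}\le\Lambda^K|\sigma|$.
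\end{enumerate}
\end{prop}

\begin{proof}
Take coordinates $x=(x_1,y)$ with $e=(1,0)$. Let $\ell=\Lambda^{-k}$, where $k$ is large compared with all the exponents $C$ below, which do not depend on it. Put
$$\delta=\ell^{1/12},\qquad M=\lfloor\ell^{-1/16}\rfloor,\qquad R=(\ell^2,\ell^{1/3},\dots,\ell^{1/3}).$$
We work in the half-space $\{t-x_1\le2\ell\}$, and $D'$ is its intersection with $D$.

Extend $S$ to $\R$ by constants. Convolve it at scale $\ell^{1/2}$ with a nonnegative kernel of Gevrey class $2$ supported in $[0,1]$. The result $\tilde S$ vanishes on $\R_-$, and $|\tilde S-S|\le\Lambda\ell^{1/2}$. Let $\chi:\R\to[0,1]$ be of Gevrey class $2$, equal to one on $[-1,1]$ and supported in $[-2,2]$. Define
$$\mathsf s(t,x)=\tilde S\Big(\frac{t-x_1}\ell\Big)\prod_j\chi\big(y_j/\ell^{1/4}\big).$$
This function is constant along $\d_t+\d_1$, and it is supported in
$$\Sigma=\{0\le t\le T,\ 0\le t-x_1\le2\ell,\ |y_j|\le2\ell^{1/4}\}\subset D.$$
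Let $g=\d_tu-w(t)$. At each point of $\Sigma$,
\begin{equation}\label{eq:frozen}
|\mathsf s-\mathsf s(t,x)|_R+|g|_R\le\Lambda^C\delta.
\end{equation}
For functions supported in $\Sigma$, and $0\le j\le M$, set
$$\|h\|_j=\sup_\Sigma\frac{|h|_{(1-j/2M)R}}{W(t)}.$$
A dot now denotes $\d_t+\d_1$.

\smallskip\noindent\emph{Step 1: transport.} Given $h$ with $\|h\|_j\le\delta^{1/2}$, solve
\begin{equation}\label{eq:X}
\dot X=-\tfrac i2\big(f(w+X)-f(w)\big)+h,\qquad X|_{t=0}=\sigma\mathsf s|_{t=0}.
\end{equation}
The solution is supported in $\Sigma$. Along a ray, \eqref{eq:X} is a differential equation in the algebra of jets. Let $s_0$ be the value of $\mathsf s$ on this ray, and regard $V(t,s_0)$ as a constant jet. By \eqref{eq:comp}, $\tilde X=X-V(t,s_0)$ solves
$$\dot{\tilde X}=\cL\big(w+V(t,s_0)\big)\tilde X+O(\Lambda^C|\tilde X|^2)+h,$$
in the jet norm. The matrix in this equation is numerical, with propagator at most $\Lambda^CW(t)/W(t')$. By \eqref{eq:frozen}, Duhamel's formula and continuity,
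\begin{equation}\label{eq:Xest}
\|\tilde X\|_j\le\Lambda^C(\delta+\|h\|_j),\qquad\|X\|_j+\|\dot X\|_j\le\Lambda^C.
\end{equation}
The same argument, applied to a difference, shows that $h\mapsto(X,\dot X)$ is $\Lambda^C$-Lipschitz for $\|\cdot\|_j$.

Define $U$ by
$$(\d_t-\d_1)U=2X,\qquad U(0,x)=\int_{x_1}^\infty X(0,x_1',y)\,dx_1',$$
and put $Y=\frac12\dot U$. Then
$$\d_tU=X+Y,\qquad\square U=2\dot X-\Delta_yU,\qquad(\d_t-\d_1)Y=\dot X,\qquad Y|_{t=0}=0.$$
Both $U$ and $Y$ are supported in $\Sigma$. The characteristics of $\d_t-\d_1$ cross $\Sigma$ in time $\ell$, and $W$ is nondecreasing. Therefore
$$\|U\|_j+\|Y\|_j\le C\ell\big(\|X\|_j+\|\dot X\|_j\big).$$
By \eqref{eq:gev}, $\|\Delta_yU\|_{j+1}\le CM^4\ell^{1/3}(\|X\|_j+\|\dot X\|_j)$, and $M^4\ell^{1/3}\le\delta$. Since $U$ and $Y$ are linear in $X$, these bounds also hold for differences.

\smallskip\noindent\emph{Step 2: iteration.} Set
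\begin{align*}
\cG(X,Y)&=f(w+g+X+Y)-f(w+g)-f(w+X)+f(w),\\
H(h)&=\tfrac12\Delta_yU-\tfrac i2\cG(X,Y).
\end{align*}
Then
\begin{equation}\label{eq:res}
\square U+i\big(f(\d_tu+\d_tU)-f(\d_tu)\big)=2\big(h-H(h)\big).
\end{equation}
By \eqref{eq:comp} at $z=w+V(t,s_0)$, the Lipschitz constant of $\cG$ is at most $\Lambda^C\delta^{1/2}$ in $X$ and $\Lambda^C$ in $Y$. On the ball $\|h\|_j\le\delta^{1/2}$, Step~1 thus gives
$$\|H(h)-H(h')\|_{j+1}\le\Lambda^C\delta^{1/2}\|h-h'\|_j\le\tfrac13\|h-h'\|_j.$$
Moreover,
$$\cG\big(V(t,s_0),0\big)=\int_0^{s_0}\big(Df(w+V+g)-Df(w+V)\big)\d_sV\,ds$$
has jet norm at most $\Lambda^C\delta W(t)$. With \eqref{eq:Xest}, this yields $\|H(0)\|_1\le\Lambda^C\delta$.

The iterates $h_0=0$, $h_{j+1}=H(h_j)$ are therefore defined for $j<M$, and satisfy $\|h_j\|_j\le\delta^{1/2}$ and $\|h_{j+1}-h_j\|_{j+1}\le3^{-j}\Lambda^C\delta$. From now on, $X,Y,U$ are those associated with $h=h_{M-1}$. With $\rho=\ell^2/2$, the right side of \eqref{eq:res} has norm $|\cdot|_\rho$ at most $e^{-M}$.

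\smallskip\noindent\emph{Step 3: correction.} Let $v=\d_t(u+U)$. At each point of $D'$, there is a $\Lambda$-admissible number $z$ with $|v-z|_\rho\le\Lambda^C\delta^{1/2}$. Hence
$$f(v+q)=\sum_{j,l\geq0}c_{jl}\,q^j\bar q^{\,l},\qquad|c_{jl}|_\rho\le\Lambda^{C(1+j+l)}.$$
For functions on $D'(t)$, use the norm
$$[q]=\sup_\gamma\frac{(\rho/2)^{|\gamma|}}{\gamma!^2}\sum_{|\beta|\le d}\rho^{|\beta|}\|\d^{\gamma+\beta}q\|_{L^2(D'(t))}.$$
Leibniz' formula gives $[cq]\le C[q]\sup|c|_\rho$.

Let $e'$ be a unit vector with $e\cdot e'=1-\ell$, so that $|e'-e|=\sqrt{2\ell}$. This is where we need $d\geq2$. The convex set $D'(t)$ lies between $B(te',\ell)$ and $B(0,\Lambda)$, so its Sobolev constants are at most $\ell^{-C}$. Thus
$$|q|_{\rho/2}\le\ell^{-C}[q],\qquad[q_1q_2]\le\ell^{-C}[q_1][q_2].$$
The factors $\ell^{-C}$ affect only the terms with $j+l\geq2$. It follows that $q\mapsto f(v+q)-f(v)$ is $\Lambda^C$-Lipschitz on the ball $[q]\le e^{-M/2}$.

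We now solve, in $D'$ and with zero Cauchy data,
$$\square Q=-i\big(f(v+\d_tQ)-f(v)\big)-2\big(h-H(h)\big).$$
By finite speed of propagation, the linear equation can be solved in $D'$, and the energy inequality gives $[\d_tQ(t)]\le\int_0^t[\square Q]$. Picard's iteration converges, and
$$[\d_tQ]\le\exp(\Lambda^C-M)\le e^{-M/2}.$$

The function $u'=u+U+Q$ solves the equation in $D'$. It is smooth in $x$, hence in $t$ by the equation. If $K$ is large compared with $k$, then $(u',D',e')$ is $\Lambda^K$-regular and (ii) holds. The data of $u'-u$ are $U|_{t=0}$ and $\sigma\mathsf s|_{t=0}$, which are real. Multiplying them by $\chi(x_1/2\ell)$ gives (iii).

Finally, at the point $(t,te')$ we have $t-x_1=\ell t$ and $|y|\le\sqrt{2\ell}$, so $\mathsf s=\tilde S(t)$. By \eqref{eq:frozen} and \eqref{eq:Xest},
$$w'(t)=w(t)+V(t,\tilde S(t))+O(\Lambda^C\delta^{1/2}),$$
which gives (i).
\end{proof}

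\section{The cascade}\label{sec:cascade}

We first design the modulation. If $w=e^{-i\tau/2-i\psi(\tau)}$ and $V=e^{-i\tau/2}X$, then \eqref{eq:ray} becomes
\begin{equation}\label{eq:model}
\dot X=-i\nu(|z|)z,\qquad z=e^{-i\psi}+X.
\end{equation}

\begin{lem}\label{lem:pump}
There is $\lambda=\lambda(p)>0$ such that for every $L>1$ one can find a Lipschitz function $\psi:\R\to[-1,1]$ with the following properties. It is periodic for $\tau\le0$, and it vanishes at $\tau=0$ and for $\tau\geq\tau_*$. Equation \eqref{eq:model} has an unstable family $X_*$ with exponent $\lambda$, and $z_*=e^{-i\psi}+X_*$ satisfies $|z_*|\geq1/2$. On some compact interval $I\subset[0,1]$ of positive length,
$$|z_*(\tau_*,s)|>L,\qquad\d_s|z_*(\tau_*,s)|>0.$$
\end{lem}

\begin{proof}
The linearization at $X=0$ is
$$\dot\phi=\tfrac{p-1}2\,\mathcal N_\psi\phi,\qquad\mathcal N_\psi\phi=-ie^{-i\psi}\re(e^{i\psi}\phi).$$
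Here $\mathcal N_\psi^2=0$ and $\operatorname{tr}(\mathcal N_0\mathcal N_1)=-\sin^21$. Let $\psi$ take the values $1$ and $0$ alternately, each for a time $6/(p-1)$. The monodromy $(\mathrm{Id}+3\mathcal N_0)(\mathrm{Id}+3\mathcal N_1)$ has determinant one and trace $2-9\sin^21<-2$, so it is hyperbolic. It has no pure imaginary eigenvector: such a vector is fixed by the left factor, so it would be an eigenvector of the right factor, which is unipotent.

These properties persist for a periodic Lipschitz function $\psi$, close in $L^1$ to the square wave, with $\psi(0)=0$. Doubling the period makes the multipliers positive. This defines $\psi$ for $\tau\le0$, and $\lambda$. Choose $\phi_+$ small with $\re\phi_+(0)>0$. By \eqref{eq:unst}, $|z_*|\geq1/2$ for $\tau\le0$, and $|1+X_*(0,s)|>1$ for $s>0$.

For $\tau\geq0$, we take $|\psi|\le\eta$, with $\eta$ small. Write $1+X=\rho e^{-i\theta}$, so that $\big||z|-\rho\big|\le\eta$. For $\rho\geq1/2$,
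\begin{equation}\label{eq:polar}
\dot\rho=\nu(|z|)\big(\sin(\theta-\psi)-\sin\theta\big),\qquad\dot\theta=\nu(|z|)\big(1+O(\eta)\big).
\end{equation}
We define $\psi$ by the usual feedback for pumping a swing, applied to the trajectory $s=1$. Keep $\psi=0$ until $\cos\theta=0$, and then put $\psi=-\eta\cos\theta$. On this trajectory, $\rho$ starts above one and
$$\frac{d\rho}{d\theta}=\eta\cos^2\theta\,\big(1+O(\eta)\big).$$
So $\rho$ increases, and $\dot\theta$ has a positive lower bound independent of $\eta$. Let $\tau_*$ be the first zero of $\cos\theta$ at which $\rho\geq2L$, and put $\psi=0$ afterwards. Then $\eta\tau_*$ is bounded as $\eta\to0$.

Now consider the other trajectories, for this function $\psi$. They exist up to $\tau_*$, because $\big|\frac d{d\tau}|z|\big|\le|\dot\psi|$. They start from $\rho\geq1$. Where $1/2\le\rho\le1$, \eqref{eq:polar} gives $|\dot\rho|\le C\eta(1-\rho+\eta)$. Hence $1-\rho\le\eta e^{C\eta\tau_*}=O(\eta)$, and $|z_*|\geq1/2$ if $\eta$ is small. The interval $I$ exists because $|z_*(\tau_*,0)|=1$ and $|z_*(\tau_*,1)|\geq2L$.
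\end{proof}

The induction hypothesis says that a family rotates almost freely, and contains an arc on which the modulus is almost constant while the phase moves by three radians. We write $\osc$ for the diameter of the range of a function.

\begin{defin}\label{def:level}
Let $\Lambda=\exp\sqrt N$. A \emph{state of level $N$} consists of a $\Lambda$-regular triple on $[0,T]$, with trace $w$, a $\Lambda$-tame family $V$ over $w$, an amplitude $A\in[1/\Lambda,\Lambda]$ and a time $t_0\geq1/\Lambda$. With $b=A^{p-1}$, we require that $T=t_0+N^4/b$, that
\begin{equation}\label{eq:F}
\osc_{[t_0,T]}E_w\le AN^{-20},
\end{equation}
and that for some $\vartheta\in\R$ and some $\Lambda$-Lipschitz map $\varsigma:[0,3]\to[0,1]$,
\begin{equation}\label{eq:D}
\big|w(t_0)+V(t_0,\varsigma(\theta))-Ae^{i(\vartheta-\theta)}\big|\le AN^{-3},\qquad0\le\theta\le3.
\end{equation}
\end{defin}

Fix $m$ large compared with $m_0$ and with the exponents $C$ in the next proof. Then set
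$$\kappa=(mK)^2,$$
choose $L$ with $L\geq2\kappa^{20}$ and $L^{p-1}\geq2\kappa^4$, and take $\psi$ from Lemma~\ref{lem:pump}. The constants implied by $O(\cdot)$ and $\asymp$ may depend on these choices.

\begin{prop}\label{prop:step}
Consider a state of level $N\geq N_0(p,d)$. For a suitable $S$, the triple given by Proposition~\ref{prop:add}, applied with $\Lambda^m$ in place of $\Lambda$ and restricted to an interval $[0,T']$, is part of a state of level $N'=\kappa N$. Moreover,
$$A'\geq2A,\qquad t_0<t_0'<T'\le T,\qquad|w'(t_0)|\geq A/2,\qquad W'(t_0)\le\exp(-N'^{3/4}).$$
\end{prop}

\begin{proof}
\emph{Step 1: the new trace.} Let $\Pi$ be the period in Lemma~\ref{lem:pump}. Take $\tau_1\in\Pi\mathbb N\cap[N,N+\Pi]$, and use the time variable $\tau=b(t-t_0)-\tau_1$. The function $\phi=\d_sV(\cdot,0)/\sigma$ solves $\dot\phi=\cL(w)\phi$, $\phi(0)=1$. Choose $\theta_1\in\{1,2\}$ so that $e^{-i(\vartheta-\theta_1)}\phi(t_0)$ makes an angle at least $1/2$ with the stable line $\R\phi_-(0)$. Define
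$$S(t)=0\quad\text{for }t\le t_0-\Lambda^{-m},\qquad S(t)=\varsigma\big(\theta_1+\psi(\tau)\big)\quad\text{for }t\geq t_0,$$
and let $S$ be affine in between. It is $\Lambda^m$-Lipschitz. Proposition~\ref{prop:add} gives a $\Lambda'$-regular triple, where $\Lambda'=\Lambda^{mK}=\exp\sqrt{N'}$, and
\begin{equation}\label{eq:newtrace}
|w'(t)-w(t)-V(t,S(t))|\le\Lambda^{-m}.
\end{equation}

This has three consequences. First, $w'$ is $2\Lambda$-admissible, and
\begin{equation}\label{eq:w1}
\int_0^{t_0}\|\cL(w')-\cL(w)\|\,dt\le\Lambda^{C-m}.
\end{equation}
Second, by \eqref{eq:F}, Lemma~\ref{lem:free} applies to $(w+V(\cdot,\varsigma(\theta)))/A$ from time $t_0$ on. Together with \eqref{eq:D}, it gives, for $-\tau_1\le\tau\le\tau_*$,
\begin{equation}\label{eq:w2}
\frac{w'}{\cF}=e^{-i\psi(\tau)}+O(N^{-2}),\qquad\text{where }\cF(t)=Ae^{i(\vartheta-\theta_1)-ib(t-t_0)/2}.
\end{equation}
In particular $|w'(t_0)|\geq A/2$. Third, $S$ is constant for $\tau\geq\tau_*$. By \eqref{eq:ray} and \eqref{eq:newtrace}, $E_{w'}-E_w$ varies there by at most $\Lambda^{C-m}$. So
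\begin{equation}\label{eq:w3}
\osc_{\{\tau\geq\tau_*\}}E_{w'}\le2AN^{-20}.
\end{equation}

\smallskip\noindent\emph{Step 2: the new family.} By the choice of $\theta_1$, there is a real $\sigma'$ with
$$\sigma'\phi(t_0)/\cF(t_0)=e^{-\lambda\tau_1}\big(\phi_+(0)+\beta\phi_-(0)\big),\qquad\beta=O(1).$$
Let $V'$ be the family of size $\sigma'$ over $w'$. Notice that $e^{-\lambda\tau_1}$ is smaller than any fixed power of $1/\Lambda$. By \eqref{eq:w1} and Lemma~\ref{lem:small},
$$|\d_sV'-\sigma'\phi|\le\Lambda^{-1}|\sigma'\phi|\quad\text{on }[0,t_0].$$
Hence $W'(t_0)=O(\Lambda^2e^{-\lambda N})\le\exp(-N'^{3/4})$.

For $t\geq t_0$, the function $X=V'/\cF$ solves
$$\frac{dX}{d\tau}=\frac i2X-\frac i2\big(f(\omega+X)-f(\omega)\big),\qquad\omega=w'/\cF.$$
For $\omega=e^{-i\psi}$, this is \eqref{eq:model}. By \eqref{eq:w2}, Lemma~\ref{lem:saddle} applies. On $-\tau_1\le\tau\le\tau_*$, we obtain $|w'+V'|\asymp A$ and $|\d_sV'|\asymp Ae^{\lambda\tau}$. Let $Z_0(s)$ be the value of $(w'+V')/A$ at $\tau=\tau_*$. Then $\d_sZ_0=O(1)$, and on $I$,
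\begin{equation}\label{eq:ramp}
|Z_0|\geq L,\qquad0<\d_s|Z_0|\asymp1.
\end{equation}

For $\tau\geq\tau_*$, \eqref{eq:w3} allows us to use Lemma~\ref{lem:free}. Up to time $T$, we still have $|w'+V'|\asymp A$, and $|\d_sV'|$ changes by a factor at most $O(N^4)$. Putting the three regimes together, we see that $V'$ is $\Lambda^2$-tame on $[0,T]$, hence $\Lambda'$-tame.

\smallskip\noindent\emph{Step 3: the new arc.} Let $t_0'=t_0+N^4/(2b)$ and $\tau_2=N^4/2-\tau_1-\tau_*$. By Lemma~\ref{lem:free}, at time $t_0'$,
$$(w'+V')/A=Z_1(s)+O(N^{-12}),\qquad Z_1=Z_0\,e^{-i|Z_0|^{p-1}\tau_2/2}.$$
By \eqref{eq:ramp}, $0<-\d_s\arg Z_1\asymp N^4$ on $I$. Let $s_1$ be the left end of $I$, and define
$$A'=A|Z_0(s_1)|,\qquad\arg Z_1(\varsigma'(\theta))=\arg Z_1(s_1)-\theta.$$
The map $\varsigma'$ has Lipschitz constant $O(N^{-4})$. So $|Z_1|$ varies by $O(N^{-4})$ on its range, and \eqref{eq:D} holds at level $N'$.

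Finally, $LA\le A'=O(A)$. The condition $L^{p-1}\geq2\kappa^4$ gives $T':=t_0'+N'^4/A'^{p-1}\le T$. The condition $L\geq2\kappa^{20}$ turns \eqref{eq:w3} into \eqref{eq:F} at level $N'$.
\end{proof}

\begin{cor}\label{cor:blow}
Consider a state of level $N\geq N_0(p,d)$, with solution $u$, whose family has size $|\sigma|\le\exp(-N^{3/4})$. There are real $\varphi_0,\varphi_1\in C_c^\infty(B(0,1/\Lambda))$ with
$$\|\varphi_j\|_{C^k}\le C(k,p,d)/\Lambda\quad\text{for every }k,$$
such that the sum of the Cauchy data of $u$ and $(\varphi_0,\varphi_1)$ blows up at a point $(T_*,x_*)\in D$, with $T_*\geq t_0$.
\end{cor}

\begin{proof}
Iterate Proposition~\ref{prop:step}. We obtain states of level $\kappa^nN$, which we index by $n\geq0$, writing $t_n$ for the time called $t_0$ in Definition~\ref{def:level}. The $t_n$ increase to a limit $T_*\le\inf T_n$. The directions converge, with $|e_\infty-e_n|\le2\Lambda_n^{-4}$. So the point $(T_*,x_*)$, where $x_*=T_*e_\infty$, lies in every $D_n$, and so does its backward cone.

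The numbers $|\sigma_n|$ and, for $n\geq1$, $W_n(t_{n-1})$ are at most $\exp(-(\kappa^nN)^{3/4})$. This quantity decays faster than any power of $1/\Lambda_n$, whereas $\Lambda_{n+1}=\Lambda_n^{mK}$. By Proposition~\ref{prop:add}(iii), the increments of the data are summable in every $C^k$, with the stated bound. By (ii), $u_n$ and $\d_tu_n$ converge in the cone, with all their space derivatives, uniformly for $t$ bounded away from $T_*$. The limit $u_\infty$ is a solution, and
$$|\d_tu_\infty-\d_tu_{n+1}|\le\Lambda_{n+1}^{-2}\qquad\text{for }t\le t_n.$$
If $p$ is not an odd integer, this shows that $\d_tu_\infty$ does not vanish. In all cases, the equation then implies that $u_\infty$ is $C^\infty$ for $t<T_*$.

Lastly, $|\nabla\d_tu_{n+1}|\le C\Lambda_{n+1}^2$. At the points $(t_n,t_ne_\infty)$ of the cone, we find
$$|\d_tu_\infty|\geq|w_{n+1}(t_n)|-1\geq2^{n-1}A-1\longrightarrow\infty.\qedhere$$
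\end{proof}

\section{The case of a plane wave}\label{sec:plane}

It remains to produce one state of high level. A free solution of the ray equation with amplitude $A$ rotates at the rate $b/2$. We show that any trace which rotates slightly faster, for long enough, will do.

\begin{prop}\label{prop:start}
Let $N$ be large, $\Lambda=\exp\sqrt N$ and $c=N^{-30}$. Let $\Lambda^{-1/2}\le A\le\Lambda^{1/2}$, with $b=A^{p-1}\le\Lambda$. Consider a $\Lambda^{1/2}$-regular triple on $[0,T]$, where $T=t_1+N^{17}/b$ and $t_1\geq0$. Assume that its trace $w$ has the following properties, for some $\vartheta\in\R$.
\begin{enumerate}
\item[(a)] On $[t_1,T]$, $|w/\cF-1|\le c^2$, where $\cF(t)=Ae^{i\vartheta-i(\frac12+c)b(t-t_1)}$.
\item[(b)] The solution of $\dot\phi=\cL(w)\phi$, $\phi(0)=1$, satisfies $|\phi(t')|\le2|\phi(t)|$ for $t'\le t\le t_1$. Moreover $e^{-i\vartheta}\phi(t_1)=\xi-i\eta$, with $\xi,\eta\geq-c|\phi(t_1)|$.
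\end{enumerate}
Then, on a shorter interval, the triple is part of a state of level $N$, with $t_0\geq t_1$ and $|\sigma|\le\exp(-N^{3/4})$.
\end{prop}

\begin{proof}
If $V$ solves \eqref{eq:ray}, then on $[t_1,T]$ the function $q=1+V/\cF$ solves
$$b^{-1}\dot q=-i\nu(|q|)q+ic(q-1)+O(c^2).$$
The remainder is $O(c^2)$ in $C^1$ near the unit circle, and vanishes at $q=1$. Put
$$q=(1+\sqrt c\,\rho)e^{-i\theta},\qquad\tau=\sqrt c\,b(t-t_1)-\tau_1,\qquad\tau_1=\lceil N\rceil.$$
Up to terms which vanish at the origin and are $O(\sqrt c)$ in $C^1$ on bounded sets, we obtain the pendulum
$$\frac{d\rho}{d\tau}=\sin\theta,\qquad\frac{d\theta}{d\tau}=\frac{p-1}2\rho.$$
The origin is a saddle with exponent $\lambda_1=\sqrt{(p-1)/2}$, and its stable line has negative slope. Take the unstable family on the separatrix $\rho=\sqrt{8/(p-1)}\,\sin(\theta/2)$, $0\le\theta<2\pi$. It satisfies $\d_s\theta>0$. Fix $\tau_*$ so that $\theta>3$ at $(\tau_*,s=1)$.

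In the coordinates $(\rho,\theta)$, the vector $\phi(t_1)$ becomes $A^{-1}(\xi/\sqrt c,\eta)$. By (b), its direction is within $O(\sqrt c)$ of the first quadrant, hence uniformly transverse to the stable line. Choose $\sigma$ so that the unstable component of $\sigma\phi(t_1)$ is $e^{-\lambda_1\tau_1}\phi_+(0)$. Then
$$|\sigma|\le2|\sigma\phi(t_1)|=O(Ae^{-\lambda_1N}).$$

Let $V$ be the family of size $\sigma$. Lemma~\ref{lem:small} applies on $[0,t_1]$, with $w'=w$. Lemma~\ref{lem:saddle} then applies up to the time $t_0$ at which $\tau=\tau_*$. Since $b(t_0-t_1)\asymp N^{16}$, we have $t_0\geq1/\Lambda$ and $t_0+N^4/b\le T$. At time $t_0$, $\rho=O(1)$, and $s\mapsto\theta$ has an inverse on $[0,3]$ with Lipschitz constant $O(1)$. This gives \eqref{eq:D}, with a new $\vartheta$ and an error $O(A\sqrt c)$.

Since $\dot\cF+\frac i2f(\cF)=-icb\cF$, assumption (a) shows that the oscillation of $E_w$ on $[t_0,t_0+N^4/b]$ is $O(AcN^4)$. So \eqref{eq:F} holds, and Lemma~\ref{lem:free} applies on this interval. By the three lemmas, $|\d_sV|$ is independent of $s$, nondecreasing in $t$ and bounded by $A$, all up to a factor $N^C$. The values of $w+V$ are $\Lambda$-admissible. Thus $V$ is $\Lambda$-tame.
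\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
Take $N$ large, $c=N^{-30}$, $b=A^{p-1}=N^{17}$, and
$$u=\frac{iA}\Omega\,e^{-i(\Omega t-kx_1)},\qquad\Omega=\frac{(\frac12+c)^2}{2c}\,b,\qquad k=\Omega-(\tfrac12+c)b.$$
Then $\Omega^2-k^2=b\Omega$, so $u$ solves \eqref{eq:nlw}. Let $D=\{0\le t\le1,\ |x|\le3-t\}$ and $e=(1,0,\dots,0)$. Since $A$ and $k$ are bounded by powers of $N$, the triple is $\Lambda^{1/2}$-regular. Its trace is $Ae^{-i(\frac12+c)bt}$, so (a) and (b) hold with $t_1=\vartheta=0$. Apply Proposition~\ref{prop:start} and Corollary~\ref{cor:blow}, and cut off the data outside $B(0,3)$.
\end{proof}

\section{The case of a supercritical pulse}\label{sec:super}

We now prove Theorem~\ref{th:pulse}. As it approaches the focus, the pulse acquires a large phase which depends on its amplitude. A ray that slowly climbs the front of the pulse therefore sees the slightly accelerated rotation required in Proposition~\ref{prop:start}.

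By scaling, we may take $r_0=1$. Let $P=(U_1+\d_zU_0)(1,\cdot)$. Changing $u$ to $-u$ if necessary, we fix $z_1$ with $P(z_1)>0$ and $P'(z_1)>0$. Set
$$N=|\log\e|^3,\qquad\Theta=N^{100},\qquad r_1=(\e^\alpha/\Theta)^{\frac1{p-2}},\qquad\mu=\e/r_1.$$
Then $\Lambda=\exp\sqrt N$ exceeds every power of $1/\e$. Since $\alpha<p-2$, $\mu$ is smaller than every power of $1/N$.

We begin by smoothing the data. The functions $z\mapsto U_j(1+\e z,z)$ are bounded in $C_c^\infty(\R)$. Truncate their Fourier transforms to $[-1/\e,1/\e]$, and multiply the results by a fixed cutoff of Gevrey class $2$, equal to one on $[-z_0,z_0]$. This changes \eqref{eq:data} by real radial functions which are $O(\e^\infty)$ in every $C^k$. We increase $z_0$ so that the new profiles are supported in $[-z_0,z_0]$ and $z_1<z_0-1$.

Let $u$ be the solution with these data. As in \cite{CR3}, the functions $v_\mp=\e^{-J}(\d_t\pm\d_r)(ru)$ satisfy
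\begin{equation}\label{eq:radial}
(\d_t\pm\d_r)v_\pm=-i\beta(r)f(v_-+v_+),\qquad\beta(r)=2^{-p}\e^\alpha r^{1-p},
\end{equation}
and $\d_tu=\e^J(v_-+v_+)/2r$. Put
$$z=\frac{t+r-1}\e,\qquad D=\{0\le t\le1-r_1/2,\ z\le z_0\},\qquad B(t)=\int_0^t\beta(1-t')\,dt'.$$

\begin{lem}\label{lem:radial}
For small $\e$, the solution exists in $D$ and vanishes for $z\le-z_0$. It satisfies $|\d_tu|_{\e^4}\le1/\e$, and
$$v_-=P(z)e^{-i|P(z)|^{p-1}B(t)}+O(\Theta^3\mu),\qquad v_+=O\big(\mathbf 1_{t\le z_0\e}+\Theta\mu\big).$$
\end{lem}

\begin{proof}
The support property is finite speed of propagation. We estimate jets in the variable $r$, with $R=\e^3$. The $k$-th derivatives of $v_\pm|_{t=0}$ are $O((C/\e^2)^kk!^2)$. So initially $|v_\pm|_R=O(1)$ and $|v_--P(z)|_R=O(\e)$, where $P(z)$ is regarded as a constant jet. In the shell $|z|\le z_0$,
$$|\beta(r)-\beta(1-t)|_R=O(\mu)\beta(1-t),\qquad\e\beta=O(\Theta\mu),\qquad B=O(\Theta).$$

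Suppose that $|v_\pm|_R$ stay below a large fixed constant up to some time. Outgoing characteristics cross the shell in time $z_0\e$, so $|v_+|_R$ exceeds the contribution of its initial data by $O(\Theta\mu)$ at most. That contribution vanishes in $D$ for $t>z_0\e$.

On an incoming characteristic, let $Z=P(z)e^{-i|P(z)|^{p-1}B(t)}$, again a constant jet, and $y=v_--Z$. Since $f$ is a polynomial,
$$\dot y=-i\beta(1-t)Df(Z)y+\beta(1-t)\,O\big(\mu+|v_+|_R+|y|_R^2\big).$$
By the formula for $Z$, the propagator of the linear part is $O(\Theta)$. Hence $\sup|y|_R=O(\Theta^3\mu+\Theta^2\sup|y|_R^2)$, and $|y|_R=O(\Theta^3\mu)$ by continuity.

This improves the assumed bound. Since \eqref{eq:radial} is solved locally by Picard's iteration in the norm $\sup|\cdot|_R$, the solution extends to $D$. Finally, $x\mapsto|x|$ is analytic, and $r\geq r_1/4\gg\e$ on the support. The formula of Fa\`a di Bruno gives $|\d_tu|_{\e^4}=O(1/r_1)$ in the variables $x$.
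\end{proof}

Consider a light ray which starts at time $0$ from a point with $z=z_1$, and which would miss the focus by the distance $(2\gamma\e r_1)^{1/2}$. The small number $\gamma>0$ is chosen below. Expanding $r(t)$ along this ray, we find for $0\le t\le1-r_1/2$,
$$z=\zeta(t)+O(\mu),\qquad\zeta(t)=z_1+\gamma r_1\frac t{1-t}.$$
So the ray stays at distance at least $\e/2$ from the boundary of $D(t)$. We move the origin to its starting point and call $e$ its direction. By Lemma~\ref{lem:radial}, $(u,D,e)$ is $\Lambda^{1/2}$-regular, and its trace is
\begin{equation}\label{eq:trace}
w=\tilde w\,\big(1+O(N^C\mu+\mathbf 1_{t\le z_0\e})\big),\qquad\tilde w=\frac{\e^JP(\zeta)}{2(1-t)}\,e^{-i\Psi},
\end{equation}
where $\Psi=P(\zeta)^{p-1}B$. Put $\tilde b=|\tilde w|^{p-1}=2P(\zeta)^{p-1}\dot B$. A direct computation gives $\dot\Psi=(\frac12+\tilde c)\tilde b$, with
$$\tilde c(t)=\gamma\,\frac{(p-1)P'(\zeta)}{2(p-2)P(\zeta)}\,\frac{r_1}{1-t}\,\big(1-(1-t)^{p-2}\big).$$
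Thus $0\le\tilde c=O(\gamma)$, and $\tilde c(t_1)\asymp\gamma$ at the time $t_1=1-r_1$. By continuity, we can choose $\gamma$ so that $\tilde c(t_1)=c=N^{-30}$. We check the assumptions of Proposition~\ref{prop:start} with
$$A=|\tilde w(t_1)|,\qquad b=\tilde b(t_1)\asymp\Theta/r_1,\qquad\vartheta=-\Psi(t_1).$$
The numbers $A$, $1/A$ and $b$ are bounded by powers of $1/\e$.

\smallskip\noindent\emph{Assumption} (a). The interval $[t_1,T]$ has length $N^{17}/b=O(r_1N^{17}/\Theta)$, so $T<1-r_1/2$. On this interval, $|\tilde w|$ has logarithmic derivative $O(1/r_1)$, and $\ddot\Psi=O(b/r_1)$. Hence $\tilde w/\cF=1+O(N^{34}/\Theta)=1+O(N^{-66})$. With \eqref{eq:trace}, this proves (a).

\smallskip\noindent\emph{Assumption} (b). Write the solution of $\dot{\tilde\phi}=\cL(\tilde w)\tilde\phi$, $\tilde\phi(0)=1$, as $e^{-i\Psi}(\tilde\xi-i\tilde\eta)$. Then
$$\dot{\tilde\xi}=\tilde b\,\tilde c\,\tilde\eta,\qquad\dot{\tilde\eta}=\tilde b\Big(\frac{p-1}2-\tilde c\Big)\tilde\xi,\qquad(\tilde\xi,\tilde\eta)(0)=(1,0).$$
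The coefficients are nonnegative, so $\tilde\xi$ and $\tilde\eta$ are nonnegative and nondecreasing. Lemma~\ref{lem:lin} applies with $\Gamma=1$ and $G=O(\Theta)$. By \eqref{eq:trace}, $\int\|\cL(w)-\cL(\tilde w)\|=O(N^C\mu)$. Therefore $|\phi-\tilde\phi|=O(N^C\mu)|\tilde\phi|$, and (b) follows.

\smallskip
Proposition~\ref{prop:start} and Corollary~\ref{cor:blow} now provide a second real perturbation. It is supported in a ball of radius $1/\Lambda$ centered in the initial shell, and it is $O(1/\Lambda)=O(\e^\infty)$ in every $C^k$. The resulting data blow up at a time $T_*\in[t_1,T]$, so $1-T_*\sim r_1$. Theorem~\ref{th:pulse} is proved.\qed

\end{document}
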